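\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\widetilde O}
\newcommand{\hO}{\widehat O}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lv}{\mathrm{lv}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\cin}{c^{\rm in}}
\newcommand{\cout}{c^{\rm out}}

\begin{document}

\begin{flushleft}
{\bf\Large Maximum skew-symmetric flows and matchings\\[3pt]
in $\tO(m)+n^{1+o(1)}$ time}

\bigskip
Claude. Autonomous unpublished manuscript
\end{flushleft}

\noindent{\bf Abstract.}
Goldberg and Karzanov solved the maximum integer skew-symmetric flow problem with one ordinary maximum flow computation and $O(nm)$ additional time. They also found a maximum matching in a general graph in $O(\sqrt n\,m\log(n^2/m)/\log n)$ time. We reduce the additional time to $m\log^{O(1)}n+n^{1+o(1)}$ in expectation, for arbitrary integer capacities.

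Consequently, a maximum matching in a general graph can be found in expected time $m\log^{O(1)}n+n^{1+o(1)}$. This is linear up to a polylogarithmic factor whenever $m\ge n^{1+\epsilon}$ for a fixed $\epsilon>0$. The same bound holds for capacitated b-matchings and bidirected flows with polynomially bounded capacities. The recent bounds $m^{1+o(1)}$ and $n^{2+o(1)}$ concern unit capacities and have a subpolynomial overhead at every density.

\section{Introduction}

An {\em IS-flow} is an integer flow in a skew-symmetric network that gives each arc the same value as its mate. The problem of finding an IS-flow of maximum value (MSFP) contains the maximum flow, matching and b-matching problems. This paper concerns the time that MSFP requires beyond that for an ordinary maximum flow. Throughout, $n$ and $m$ are the numbers of nodes and arcs, $M(n,m)$ is the time to find an ordinary integer maximum flow, and $\tO$ hides factors $\log^{O(1)}n$.

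Goldberg and Karzanov~\cite{GK04}, following an idea of Anstee~\cite{Ans}, solved MSFP in $O(M(n,m)+nm)$ time. With blocking flows and graph compression they obtained the bound $O(\sqrt n\,m\log(n^2/m)/\log n)$ for maximum matching. This improved the $O(\sqrt n\,m)$ bound of Micali and Vazirani~\cite{MV} on dense graphs. Mucha and Sankowski~\cite{MS} then gave a randomized algorithm running in matrix multiplication time.

Ordinary flows with polynomially bounded capacities were later computed in $m^{1+o(1)}$ time by Chen et al.~\cite{CKLPPS}, and in expected $\tO(m)$ time by Wice~\cite{Wice}. For nonbipartite graphs two results appeared in 2026. A preprint of OpenAI~\cite{OAI} gives a randomized $(n+m)^{1+o(1)}$-time algorithm for maximum matchings and for factors of simple graphs. Li, Li and Zhang~\cite{LLZ} give a randomized $n^{2+o(1)}$-time algorithm for MSFP in simple networks with unit capacities. Without using either result, we prove the following.

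\begin{theorem}\label{tm:main}
MSFP with arbitrary integer capacities can be solved by a Las Vegas algorithm in expected time
$$M(n,m)+\tO(m)+n^{1+o(1)}.$$
\end{theorem}

Here an arithmetic operation on input numbers counts as one step. For capacities at most $U$, Wice's algorithm turns the bound into $m\log^{O(1)}(nU)+n^{1+o(1)}$. So the subpolynomial factor multiplies only the number of nodes, and the capacities are unrestricted. We do not reach $\tO(m)$ for all graphs. For matchings in graphs with $m=n^{1+o(1)}$ edges our bound is no better than that of~\cite{OAI}.

The algorithm starts from a rounded fractional optimum, as in~\cite{Ans,GK04}, and has to cancel $k=O(n)$ units of imbalance in pairs. It performs an Edmonds-type search~\cite{Edm} from all these units at once. In place of a search forest it keeps the units spread fractionally over the searched region, so that every node holds about $k/n$ of a unit, up to logarithmic factors. An augmentation then needs only a {\em local} flow computation on $\tO(n/k)$ nodes, and on average it destroys only that much of the region. An ordinary flow problem in a growing network decides where the search continues, and the same problem yields the local flows. We solve it with a dynamic minimum-ratio cycle structure~\cite{CKLMP} that runs on a much sparser auxiliary graph. Each original arc is touched only $\tO(1)$ times on average.

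Several ingredients have known sources. That large blossoms can be disregarded when $k$ augmentations remain is also used in~\cite{LLZ}. The auxiliary graph combines Nagamochi--Ibaraki forests~\cite{NI}, cut sampling~\cite{BK,FHHP} and greedy spanners~\cite{ADDJS}; sampling of this kind was applied to incremental undirected flows in~\cite{GHRS}. We use exponential tolls as in~\cite{GaK}, and we remove a flow's residual by a cut condition as in~\cite{She}. The thresholds of Section~\ref{sec:restore} are modelled on sparse tables~\cite{IKR}.

Section~\ref{sec:pre} reduces MSFP to a balance problem and lists the results we quote. Sections~\ref{sec:grow} and~\ref{sec:local} deal with ordinary flows, first in growing networks and then locally. Section~\ref{sec:frag} introduces the search structure, and Section~\ref{sec:phase} describes and analyzes a phase of the algorithm. Section~\ref{sec:mat} gives the applications to matchings.

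\section{Preliminaries}\label{sec:pre}

``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$ for any prescribed constant $c$. Inputs to our subroutines may depend on all earlier random choices. We make polynomially many subroutine calls, so w.h.p.\ all of them succeed. The set of edges with exactly one end in $X$ is $\delta(X)$, and $\chi^v$ is the unit vector of $v$. For a degree bound $d=O(m/n+1)$, fixed below, we write
$$\hO(t)\quad\mbox{for}\quad t\cdot\bigl(d\log^{O(1)}n+n^{o(1)}\bigr).$$

\subsection{The Balance Problem}

In a {\em bidirected graph} each end of each edge has a sign $\pm1$. For a function $x$ on the edges, $\dv_x(v)$ is the signed sum of $x$ over the edge ends at $v$. Identifying mates turns a skew-symmetric network into a bidirected graph with capacities $u$. The IS-flows of value $F$ become the integer functions $0\le x\le u$ with $\dv_x=F\chi^s$, where $s$ is the source; see~\cite[Section~2.1]{GK04}.

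Given integer demands $b$, the {\em imbalance} of $v$ is $\beta(v):=b(v)-\dv_x(v)$, and the {\em defect} of $x$ is $\sum_v|\beta(v)|$. A {\em solution} is an integer function $0\le x\le u$ of defect zero.

\begin{itemize}
\item[{\em BP}:] {\sl Given are a loopless bidirected graph with at most $n$ nodes and degrees at most $d/2$, where $d=O(n)$; polynomially bounded integers $u,b$; and an integer function $0\le x\le u$ of defect at most $n$. Find a solution or assert that there is none.}
\end{itemize}

\begin{theorem}\label{tm:bp}
BP can be solved w.h.p.\ in $\hO(n)$ time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{tm:main} from Theorem~\ref{tm:bp}]
Merge parallel edges with the same signs, so that $m=O(n^2)$, and delete loops whose ends have opposite signs. Find an ordinary integer maximum flow, of value $F^*$, and average it with its mirror image. This gives a half-integer $x$ with $\dv_x=F^*\chi^s$. Its noninteger edges form an Eulerian graph. Rounding along an Euler tour of each component changes the divergence only at the start of the tour, and by at most one.

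The maximum IS-flow value lies in $[F^*-n,F^*]$ by~\cite[Section~5]{GK04}. By the symmetric decomposition theorem~\cite[Theorem~3.1]{GK04}, the nonnegative values of IS-flows are exactly the even numbers up to the maximum. So binary search leaves $O(\log n)$ problems with $b=F\chi^s$, each with a starting function of defect $k=O(n)$.

If such a problem has a solution, decompose the difference between that solution and $x$ by the same theorem, and discard the cycles. There remain $k/2$ symmetric pairs of paths, each changing an edge by at most two. Hence every edge can be confined to within $k$ of its present value. After a shift all numbers are polynomially bounded.

Subdivide the $O(n)$ loops. Replace each node by a path of copies, each copy keeping at most $\lceil m/n\rceil$ of its edges. The path edges are ordinary directed edges of large polynomial capacity, initially half full. Choose the demands so that one copy has the old imbalance and the others have none. This is an equivalent instance of BP with $O(n)$ nodes and $d=O(m/n+1)$. It is solved in $\tO(m)+n^{1+o(1)}$ time.

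Feasibility and maximality of the final IS-flow are tested in $O(m)$ time by one regular reachability computation~\cite[Theorem~2.2 and Corollary~3.4]{GK04}. We restart if the test fails or the time bound is exceeded.
\end{proof}

\subsection{Quoted Algorithms}

\begin{theorem}[{\cite[Theorem~2.1]{Wice}}]\label{tm:wice}
An integer maximum flow, or an integer flow with prescribed divergences, in a network with $p$ nodes, $q$ arcs and integer data at most $U$ can be found in expected time $(p+q)\log^{O(1)}(p+U)$.
\end{theorem}

With restarts this bound holds w.h.p., at the cost of a factor $O(\log n)$.

The next statement is a special case of the deterministic fully dynamic distance and path oracle of Haeupler, Long and Saranurak. On $p$ nodes that oracle has stretch $2^{{\rm poly}(1/\epsilon)}$ and update time $O(p^\epsilon)$; we let $\epsilon$ tend to zero slowly enough that the stretch is $O(\log p)$.

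\begin{theorem}[\cite{HLS}]\label{tm:oracle}
An initially empty undirected graph on $p\le n^{O(1)}$ nodes can be maintained under edge insertions and deletions in $n^{o(1)}$ time per node and per update. Given two nodes, the structure either asserts correctly that their distance exceeds $2\log_2p$ or returns a path between them with at most $h=\tO(1)$ edges. Such a query takes $\tO(1)$ time.
\end{theorem}

Lastly we quote the deterministic minimum-ratio cycle solver of Chen, Kyng, Liu, Meierhans and Probst Gutenberg. Circulations here may take either sign, and $\|\Delta\|_\tau:=\sum_e\tau(e)|\Delta(e)|$.

\begin{theorem}[\cite{CKLMP}]\label{tm:cycle}
Consider a digraph with at most $J$ nodes and arcs, lengths $\tau>0$, gradients $g$ and a parameter $\varepsilon>0$, all of polynomial range. For some $\kappa=J^{-o(1)}\le1$ there is a structure that maintains a circulation, initially zero. One can insert an arc, change the length and gradient of an arc, read the circulation on an arc, or request a {\em step}.

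A step either certifies that $g\cdot\Delta\ge-\|\Delta\|_\tau$ for all circulations $\Delta$, or adds a circulation $\Delta$ with $g\cdot\Delta=-\kappa\varepsilon$ and $\|\Delta\|_\tau\le\varepsilon$. It then reports a set of arcs that includes each $e$ whose value has moved by more than $\varepsilon/\tau(e)$ since $e$ was last inserted, changed or reported. Any $t$ operations take $(J+t)J^{o(1)}$ time, and $t$ steps produce $tJ^{o(1)}$ reports.
\end{theorem}

\section{Serving Terminals in a Growing Network}\label{sec:grow}

A {\em growing network} is an ordinary capacitated digraph with {\em inner nodes}, among them a source $s$, and with {\em terminals}. A terminal has a demand $\omega\in[1,n]$. It has no leaving arcs, and its entering arcs come from inner nodes other than $s$. An algorithm declares terminals {\em served}, one at a time, and eventually {\em stops}. After each service its user may add nodes, terminals and arcs.

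Let $T$ be the total demand of the served terminals. Let $\nu$ be the maximum value of a flow from $s$ to the terminals, served or not, in which no terminal receives more than its demand.

\begin{theorem}\label{tm:serve}
Let $1\le S=\tO(n)$. Suppose that we know in advance a bound $\tO(S)$ on the number of inner nodes and on the capacity leaving $s$, and a bound $\tO(dS)$ on the numbers of arcs and terminals. For some integer $L=O(\log n)$ there is an algorithm that w.h.p.\ runs in total time $\hO(S)$ and has these properties:
\begin{itemize}
\item[\rm(S1)] at all times, $T\le6\nu+S$;
\item[\rm(S2)] when it stops, every flow from $s$ to the unserved terminals has value at most $24L\nu+S$, even if it may exceed their demands.
\end{itemize}
\end{theorem}

\subsection{Links}

We first show how to route a stream of edges through few auxiliary edges, called {\em links}, without overstating any cut by much. Put $D:=\lceil\sqrt d\,\rceil$. Since $Dn^{o(1)}\le D^2+n^{o(1)}$, we have $Dn^{o(1)}=\hO(1)$.

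\begin{lemma}\label{lm:links}
Let at most $q=\tO(dp)$ undirected edges on $p=\tO(n)$ nodes arrive one at a time. In total time $\hO(p)$ one can create links $e$ with positive integer weights $w(e)$, and give each edge on arrival a simple path of $\tO(1)$ links between its ends, so that w.h.p.:
\begin{itemize}
\item[\rm(i)] there are $\tO(pD)$ links, and each link $e$ lies on at most $w(e)$ paths;
\item[\rm(ii)] at all times and for every node set $Y$, the weight of the links in $\delta(Y)$ is at most $\Lambda$ times the number of edges in $\delta(Y)$, where $\Lambda=\tO(1)$ is an integer.
\end{itemize}
\end{lemma}

\begin{proof}
Keep forests $F_1,\dots,F_D$, and put an arriving edge into the first forest where it closes no cycle. The components of the forests are nested, so binary search finds this forest. An edge placed in a forest becomes a link of weight one. Any edge that becomes a link is its own path.

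Every other edge passes through layers $1,\dots,\lceil\log_2q\rceil$ in turn. Each layer keeps a graph of links in the structure of Theorem~\ref{tm:oracle}. If the layer returns a path for the edge, we make the path simple and assign it. Otherwise we toss a coin. With probability $1/D$ the edge becomes a link of this layer, of weight $4hD$; in the other case it goes on to the next layer. A link $e$ leaves the graph of its layer once it lies on $w(e)$ paths. An edge that passes all layers becomes a link of weight one.

The graph of a layer always has girth greater than $2\log_2p$, and hence $O(p)$ edges. So if $q_i$ edges reach layer $i$, that layer creates at most $O(p)+q_i/(4D)$ links. If $N$ tosses give $N'$ successes, then $2^{-N'}(1-\frac1{2D})^{-N}$ is a martingale. Thus w.h.p.\ $N\le2DN'+O(D\log n)$ at all times. It follows that $q_{i+1}\le q_i/2+\tO(pD)$, which gives (i) and the time bound.

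For (ii) only the links of weight $4hD$ need attention. Fix an index $i\le D$ and a nonempty set $I\subseteq\{1,\dots,q\}$. When a coin is tossed for an edge, $F_i$ already joins its ends. Call the toss {\em marked} if the joining path has an odd number of edges whose arrival numbers lie in $I$. This is determined before the toss. So, if $N$ marked tosses give $N'$ successes, then $2^{N'}(1+1/D)^{-N}$ is a martingale. The maximal inequality and a union bound show that w.h.p.
$$N'\le2N/D+O(|I|\log n)$$
for all $i$, all $I$ and all times.

Now let $\delta(Y)$ contain $r$ edges. Some $F_i$ contains at most $r/D$ of them; let $I$ consist of their arrival numbers. If $I$ is empty, no coin was tossed for an edge of $\delta(Y)$. Otherwise the marked tosses are exactly the tosses for edges of $\delta(Y)$, and there are $O(r\log n)$ of them. Hence $\delta(Y)$ contains $O(r\log n/D)$ links of weight $4hD$.
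\end{proof}

Summing (ii) over the singletons shows that the total weight of the links is at most $\Lambda q$.

\subsection{The Serving Algorithm}

Let $q\ge S$ be the given bound on the number of arcs. Let $L$ be a sufficiently large multiple of $\lceil\log_2n\rceil$, and put
$$\zeta:=\frac S{41L},\qquad \mu:=\frac\zeta q,\qquad \theta:=\frac1{200\Lambda L}.$$
Truncate the capacities at the bound on the capacity leaving $s$, and round them up to positive multiples of $\mu$. Call the result $u$. This increases $\nu$ by at most $\zeta$. In speaking of paths and circulations we identify all terminals with $s$. An arc $a$ has {\em reward} $r(a)=1$ if it enters a terminal, and $r(a)=0$ otherwise.

The algorithm keeps a function $f\ge0$ on the arcs, which never decreases, and a signed function $y$ on arbitrarily oriented links. Both start at zero, and together they always form a circulation. A terminal is served as soon as its inflow under $f$ reaches its demand. Let $F:=r\cdot f$, so that $T\le F$. The {\em toll} of an arc is
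$$c(a):=\frac\mu{u(a)}\,2^{\lfloor Lf(a)/u(a)\rfloor}.$$

An arc is in {\em class} $j\ge0$ while $2^j\mu\le f(a)+\mu<2^{j+1}\mu$. There are at most $L$ classes, and each has its own instance of Lemma~\ref{lm:links}. On entering a class, an arc $a$ is fed to that instance. It receives a path $P(a)$ from its tail to its head, which we regard as a signed incidence vector. A {\em push} on an arc $a$ of class $j$ adds $\alpha:=2^j\mu\theta/(8\Lambda L)$ to $f(a)$ and subtracts $\alpha P(a)$ from $y$. An arc undergoes $\tO(1)$ pushes in each class.

For a link $e$ of class $j$ define
$$W(e):=2^j\mu\,w(e),\qquad R(e):=\frac{W(e)}{8\Lambda L}.$$
One push moves $y(e)$ by at most $\theta R(e)$, and all pushes together move it by at most $W(e)$. Note that $\theta W(e)/R(e)=1/25$. Let $J=\tO(SD)$ bound the total number of links and inner nodes, and put $\gamma_0:=\zeta/J$.

The life of a link is divided into {\em stages}, and each stage into {\em periods}. In stage $i=0,1,\dots$ the link has {\em strength} $\gamma=2^i\gamma_0$. We measure three changes of $y(e)$, all in units of $R=R(e)$:
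\begin{itemize}
\item $t$ is the change from the start of the stage to the start of the current period;
\item $l$ is the change due to pushes in the current period;
\item $z$ is the change due to steps, defined next, in the current period.
\end{itemize}
The {\em price} and {\em tolerance} of the link are
$$\pi(e):=2\gamma t/R,\qquad \tau(e):=\theta\gamma/R.$$
Both are constant during a period.

The links are kept in the structure of Theorem~\ref{tm:cycle}, with $\varepsilon:=\kappa\theta^2\gamma_0/100$, lengths $\tau$ and gradients $g:=\pi+6\gamma\tilde z/R$. Here $\tilde z$ is the value of $z$ read at the latest report of the link, and is zero at the start of a period. The circulation produced by a step is added to $y$.

A period ends when $|l|\ge\theta$ or $|\tilde z|\ge\theta$. We then read $z$ exactly. The stage ends too if
$$(t+z+l)^2+\sum z^2\ge1,$$
where the sum is over all periods of the stage. Observe that always $|l|,|z|\le2\theta$, so that $y(e)$ moves by at most $2R(e)$ during a stage.

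Call an arc $a$ {\em eligible} if it does not enter a served terminal and
\begin{equation}\label{eq:elig}
c(a)-r(a)<\pi\cdot P(a)+7\|P(a)\|_\tau .
\end{equation}
{\em The algorithm pushes on an eligible arc whenever one exists. Otherwise it requests a step, and it stops if the step returns a certificate.}

\begin{lemma}\label{lm:energy}
Let $\Theta$ be the sum of $\alpha\,c(a)$ over all pushes so far, each toll being taken before the push. Let $N$ be the number of steps that added a circulation. Then
$$\tfrac12\sum_e\gamma(e)+\Theta+\tfrac12\kappa\varepsilon N\le F+\zeta.$$
\end{lemma}

\begin{proof}
Define the {\em work} of a period, finished or not, to be $\gamma\,(2t(z+l)+3z^2)$. Let $\Psi$ be the total work of all periods of all links, plus $\Theta-F$.

A push changes $\Psi$ by exactly $\alpha(c(a)-r(a)-\pi\cdot P(a))$. Strengths never decrease, so by~\eqref{eq:elig} all pushes together raise $\Psi$ by at most $7\sum_e\tau(e)W(e)=\frac7{25}\sum_e\gamma(e)$.

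Throughout a step we have $|z-\tilde z|\le2\kappa\theta/100$. So the derivative of the work with respect to $y(e)$ differs from $g(e)$ by at most $0.12\,\kappa\tau(e)$. Therefore the step lowers $\Psi$ by at least $\kappa\varepsilon/2$.

On the other hand,
$$2t(z+l)+3z^2\ge (t+z+l)^2-t^2+z^2-2l^2.$$
Apart from the terms $-2l^2$, the right-hand sides sum to at least $1$ over a finished stage, and to at least $0$ over the current one. Over the whole life of a link, $\sum l^2\le2\theta W/R=2/25$. The strengths of its finished stages sum to $\gamma(e)-\gamma_0$. So its total work is at least $\gamma(e)-\gamma_0-\frac4{25}\gamma(e)$. Comparing the two bounds on $\Psi$ and using $J\gamma_0=\zeta$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:serve}]
No terminal receives more than twice its demand, so $F\le n^{O(1)}$. By Lemma~\ref{lm:energy} and the choice of $L$, every link has at most $L$ stages. Hence
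\begin{equation}\label{eq:y}
|y(e)|\le2LR(e)=W(e)/(4\Lambda).
\end{equation}

A push on $a$ has size at most $u(a)/(2L)$. So at least $u(a)/(2L)$ units were pushed on $a$ at each earlier value of its toll. Therefore
\begin{equation}\label{eq:toll}
u\cdot c\le\zeta+4L\Theta\le\zeta+4L(F+\zeta).
\end{equation}
The right-hand side is less than $\mu2^L$, so $f<u$ at all times.

We prove (S1). The numbers $2^j\mu$, over the classes that $a$ has entered, sum to at most $2(f(a)+\mu)$. By~\eqref{eq:y} and Lemma~\ref{lm:links}(ii), the total of $|y|$ on any cut is at most the total of $(f+\mu)/2$ on the arcs of that cut. By the max-flow min-cut theorem, some signed function $f'$ on the arcs with $|f'|\le(f+\mu)/2$ has the same divergence as $y$. So $\bar f:=f+f'$ is a circulation, and
$$(f-\mu)/2\le\bar f\le(3f+\mu)/2.$$
Under $\bar f$ the terminals receive at least $(F-\zeta)/2$. Now join each terminal to a common sink by an arc whose capacity is its demand. Evaluating $\bar f$ on a minimum cut of this network shows that the terminals receive at most $3(\nu+\zeta)+\zeta$. Thus
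\begin{equation}\label{eq:F}
T\le F\le6\nu+9\zeta,
\end{equation}
which gives (S1).

We prove (S2). At the stop, $|g-\pi|\le6\tau$, so the certificate gives $\pi\cdot\Delta\ge-7\|\Delta\|_\tau$ for every circulation $\Delta$ on the links. Let $f^*$ be a flow as in (S2), without cycles, and put $\Delta:=\sum_af^*(a)P(a)$. This is a circulation. No arc is eligible, so
$$(c-r)\cdot f^*\ge\pi\cdot\Delta+7\|\Delta\|_\tau\ge0.$$
Hence the value $r\cdot f^*$ is at most $u\cdot c$. By~\eqref{eq:toll} and~\eqref{eq:F} this is at most $24L\nu+41L\zeta=24L\nu+S$.

It remains to bound the time. A link has at most $L(\theta^{-2}+1)+W/(\theta R)=\tO(1)$ periods. We retest the eligibility of an arc after a push on it, and when a period ends on its path. Since $\sum_ew(e)\le L\Lambda q$, all pushes and tests take $\tO(q)$ time. By~\eqref{eq:F} we have $F=\tO(S)$, so Lemma~\ref{lm:energy} gives $N\le Jn^{o(1)}$. The structure of Theorem~\ref{tm:cycle} therefore takes $Jn^{o(1)}=\hO(S)$ time.
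\end{proof}

\section{Local Maximum Flows}\label{sec:local}

Consider an ordinary network with source $s$ and sink $t$, given by adjacency lists. Its capacities are polynomially bounded multiples of a common number $n^{-O(1)}$. Every other node $v$ has a weight $\omega(v)\in[1,n]$, an arc $(v,t)$, and $O(d\,\omega(v))$ further leaving arcs. Call $v$ {\em poor} if the capacity of $(v,t)$ is less than $\omega(v)$.

\begin{lemma}\label{lm:local}
Let $1\le S=\tO(n)$. Suppose that at most $S$ arcs leave $s$ and that their total capacity is at most $S$. In $\hO(S)$ time one can w.h.p.\ find one of the following:
\begin{itemize}
\item[\rm(i)] a set of poor nodes of total weight at least $2S$;
\item[\rm(ii)] a maximum flow, together with the set of nodes reachable from $s$ in its residual network.
\end{itemize}
\end{lemma}

\begin{proof}
We return (i) as soon as the poor nodes met have weight $2S$ or more. We keep a flow and a bound $r\le S$ on the value by which it can still be increased. Call a node {\em spent} if it is poor or its arc to $t$ has residual capacity less than half its weight. The spent nodes that are not poor have total weight at most $2S$.

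A {\em round} applies Theorem~\ref{tm:serve} to a growing part of the residual network, with capacities measured in the unit $\eta:=r/(2S)\le1/2$. A new source is joined to $s$ by an arc of $2S$ units, and we begin by scanning $s$. To {\em scan} $v$, make it an inner node and treat each residual arc $(v,w)$ with $w\ne t$ as follows. If $w$ is scanned or spent, add the arc, and scan $w$ if this has not been done. Otherwise add an arc of the same capacity from $v$ to a terminal that stands for $w$ and has demand $\omega(w)$. When that terminal is served, scan $w$ and add a copy, directed to $w$, of each arc entering the terminal.

Here $\nu\le2S$. By (S1) the scanned nodes have total weight $O(S)$, so the size bounds of Theorem~\ref{tm:serve} hold. (Arcs reversed in earlier rounds add only $\tO(dS)$, since there will be $\tO(1)$ rounds.)

At the stop, take the residual arcs leaving scanned nodes, together with the arcs to $t$ from all nodes met. Find a maximum flow in this network by Theorem~\ref{tm:wice}, and augment. Let its value be $\phi$. Each residual arc occurs at most twice in the growing network, and the nodes with terminals are not spent. Hence $\eta\nu\le2\phi$.

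Decompose a maximum flow of the residual network at the start of the round into paths. Those whose intermediate nodes are all scanned carry at most $\phi$. Cut off every other path at its first unscanned node. This gives a flow to unserved terminals, so by (S2) these paths carry at most $\eta(24L\nu+S)\le48L\phi+r/2$. After the augmentation we may therefore replace $r$ by
$$\Bigl(1-\frac1{100L}\Bigr)r\ \ge\ \min\{r-\phi,\ 48L\phi+r/2\}.$$

After $O(\log^2n)$ rounds $r$ is below the common unit of the capacities, and the flow is maximum. Every node then reachable from $s$ is spent, so a graph search finds them all within the time bound.
\end{proof}

\section{Fragments and Fractional Solutions}\label{sec:frag}

We return to BP. Replace each edge by two parallel {\em twins} with the same signs: one has capacity and value $x$, and the other has capacity $u-x$ and value $0$. Then every edge is {\em at a bound}, that is, empty or full, and all degrees are at most $d$. To {\em resplit} two twins is to add them up and divide them again in this way.

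A {\em fragment} is a node set $X$, with {\em reference values} $r_X(e)\in\{0,u(e)\}$ for $e\in\delta(X)$, that has the following property.
\begin{itemize}
\item[(K)] For each $y\in X$ and each $\xi=\pm1$, the reference values extend to integer values on the edges inside $X$, within capacities, so that $y$ has imbalance $\xi$ and all other nodes of $X$ have imbalance $0$.
\end{itemize}
This is the analog of a factor-critical set. We define
$$\beta(X):=1-\sum_{e\in\delta(X)}|x(e)-r_X(e)|,$$
which is an affine function on the box $0\le x\le u$.

For integer $x$, the sum of the imbalances in $X$ has the parity of $b(X)+x(\delta(X))$. By (K), therefore, a solution cannot agree with $r_X$ on all of $\delta(X)$. So every solution satisfies $\beta(X)\le0$.

Conversely, let $x$ be integer on $\delta(X)$, with $\beta(X)\in\{0,1\}$. Then $X$ can be {\em expanded}: its inner edges can be given integer values so that the defect inside $X$ equals $\beta(X)$. For $\beta(X)=1$ this is (K). For $\beta(X)=0$, a single boundary edge deviates from its reference, by one unit. We apply (K) to its end $y$, with the sign $\xi$ that cancels the deviation.

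The algorithm keeps a family of disjoint {\em cells}. A cell $v$ is either a single node with a sign $\sg(v)=\pm1$, or a fragment with $\sg(v)=1$. Its {\em excess} is $\ex(v):=\sg(v)\beta(v)$, and $\vol(v)$ is its number of nodes. Nodes outside all cells are {\em idle}. Edges inside a fragment are {\em hidden}, and every other edge is either {\em active} or {\em passive}. An edge joining two cells is {\em straight} if a change of its value moves the two excesses in opposite directions. We maintain these conditions:
\begin{itemize}
\item[(I1)] idle nodes have imbalance zero, and cells have nonnegative excess;
\item[(I2)] active edges are straight, and their values may be fractional;
\item[(I3)] passive edges have integer values, and between iterations they are at bounds.
\end{itemize}

The cells and active edges form an ordinary network, the {\em active network}, in which excess moves from cell to cell. For a set $Y$ of cells, let $\cin(Y)$ and $\cout(Y)$ be the residual capacities of active edges for moving excess into and out of $Y$. The {\em rank} of $Y$ is
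$$\rho(Y):=\ex(Y)+\cin(Y).$$
This is the excess that $Y$ has when each of its active boundary edges is put at the bound most favourable to $Y$. So $\rho$ is integer-valued and does not depend on the values of active edges. It is also submodular.

A passive edge of positive capacity is {\em open at} a cell $v$ if moving it off its bound decreases $\ex(v)$. An edge that is open at two different cells is a {\em bridge}.

\begin{lemma}\label{lm:barrier}
Let $Y$ be a set of cells such that no edge is open at a cell of $Y$. If $\ex(Y)>\cout(Y)$, then BP has no solution.
\end{lemma}

\begin{proof}
Regard $\ex(Y)$ as an affine function of $x$. Changes of passive edges cannot decrease it, and changes of active edges decrease it by at most $\cout(Y)$. So it is positive on the whole box. At a solution it would be at most zero.
\end{proof}

Suppose that all cells have positive excess. Then all nonempty sets have rank at least one. By submodularity, if some set of rank one contains two given cells, then there is a unique minimal such set.

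\begin{lemma}\label{lm:shrink}
Let all cells have positive excess, and let all passive edges be at bounds. Let $e$ be a bridge between cells $v$ and $w$, and let $X$ be the minimal set of rank one containing both. Then the union of the cells of $X$ is a fragment. Replacing $X$ by this fragment amounts to contracting $X$ in the active network.
\end{lemma}

\begin{proof}
For a passive boundary edge, take its present value as the reference. For an active one, take the bound most favourable to $X$. The new fragment has $\beta=1-\cin(X)=\ex(X)$ for all values of the active edges. This proves the last assertion.

The references agree with those of any fragment $Z$ in $X$. On active edges this follows from the definition of $\beta(Z)$, and on passive edges from $\beta(Z)>0$.

To prove (K), put the boundary of $X$ at its references. By the max-flow min-cut theorem, an integer vector $\psi$ on the cells of $X$ with $\psi(X)=1$ is the excess vector for some integer values of the inner active edges if and only if $\psi(Y)\le\rho(Y)$ for all $Y\subseteq X$. Let $Z$ be the cell containing $y$.

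The vector $\chi^Z$ satisfies the condition, since nonempty sets have positive rank. We use it if $Z$ is a fragment or if $\xi=\sg(Z)$.

Otherwise we use $\psi=\chi^v+\chi^w-\chi^Z$. Here $\psi(Y)\le1$, unless $Y$ contains $v,w$ and misses $Z$. In that case $\psi(Y)=2\le\rho(Y)$ by the minimality of $X$. So $\psi$ can be realized. Moving $e$ one unit off its bound then changes $\psi$ into $-\chi^Z$.

In both cases it remains to expand the fragments in $X$. If $Z$ is a fragment, we apply (K) to it with $y$ and $\xi$.
\end{proof}

We call this operation {\em shrinking} $X$. Put $\lv(X):=\vol(X)-\max_{Z\in X}\vol(Z)$. Every active edge inside $X$ meets a cell other than the largest. So in $\tO(d\,\lv(X))$ time we can merge the smaller cells into the largest, and store the bridge and the inner active network for later expansion. A node counted in $\lv(X)$ at least doubles the volume of its cell. Hence the values $\lv$ for a fragment $Z$ and the fragments nested in it sum to $O(\vol(Z)\log n)$. By the proof above and Theorem~\ref{tm:wice}, expanding $Z$ takes $\tO(d\,\vol(Z))$ time.

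The opposite operation, {\em dissolving}, applies to a set $P$ of cells with $\cin(P)=0$. The active boundary edges of $P$ are then at bounds. By flow integrality, round the active edges inside $P$ so that all excesses stay nonnegative. Expand the fragments of $P$, make all edges meeting $P$ passive, and make all nodes of $P$ idle. Finally, each of these nodes that has nonzero imbalance becomes a new cell, called a {\em root}, with the sign that makes its excess positive.

Dissolving takes $\tO(d\,\vol(P))$ time and preserves the total excess. Since $\cin(P)=0$, it makes no edge open at a cell outside $P$.

\section{A Phase of the Algorithm}\label{sec:phase}

Theorem~\ref{tm:bp} follows from $O(\log^2n)$ applications of the next statement.

\begin{theorem}\label{tm:phase}
Given an integer $x$ of defect $k$, where $1\le k\le n$, one can w.h.p.\ in $\hO(n)$ time either decrease the defect by at least $k/(150L)$ or conclude that BP has no solution.
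\end{theorem}

At the start all edges are passive, and the nodes of nonzero imbalance are roots. Put
$$Q:=\lceil700Ln/k\rceil,\qquad H:=3\lceil\log_2n\rceil+4,\qquad K:=100HQ.$$
All values of $x$ will be multiples of $1/K$. The {\em level} of a cell is
$$\lambda(v):=K\,\ex(v)/\vol(v).$$
Between iterations all levels are at least one. In particular, a set of rank one has volume at most $K$.

To draw excess towards given cells we use the {\em backward network}, which is the residual active network with all arcs reversed. A flow in it from $v$ to $w$ prescribes a transfer of excess from $w$ to $v$.

\subsection{Restoring the Levels}\label{sec:restore}

Define the potential
$$\Phi:=\sum_v\vol(v)\bigl((H-\lambda(v))^+\bigr)^2,$$
where the sum is over all cells.

\begin{lemma}\label{lm:restore}
By moving excess along active edges, and dissolving sets $P$ with $\ex(P)\le H\vol(P)/K$, one can make all levels at least one. This takes $\hO(1)$ time per unit decrease of $\Phi$.
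\end{lemma}

\begin{proof}
While some cell has level below one, let $Y$ consist of that cell, put $j:=1$, and proceed as follows. The cells of $Y$ will always have level at most $j$.

Multiply the capacities of the backward network by $K$. Join a source to each $v\in Y$ by an arc of capacity $\vol(v)$. Join every cell $w$ to a sink by an arc of capacity $\vol(w)(\lambda(w)-j-2)^+$. Apply Lemma~\ref{lm:local} with weights $\vol$ and with $S:=\vol(Y)$.

The poor cells are those of level less than $j+3$. In case (i), replace $Y$ by the set returned, increase $j$ by three, and repeat. The volume of $Y$ at least doubles each time. So $j+2\le H-1$ throughout, and all the calls take $\hO(S)$ time for the last value of $S$.

In case (ii), let $\phi$ be the value of the flow, and let $P$ be the set of reachable cells. Perform the transfer that the flow prescribes. The giving cells stay at level at least $j+2$, and the receiving cells stay at level at most $j+1$. So $\Phi$ drops by at least $2\phi$.

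After the transfer, $\cin(P)=0$ and all levels in $P$ are at most $j+2\le H-1$. Dissolve $P$. New roots have level at least $K\ge H$, so $\Phi$ drops by at least $\vol(P)$, which pays for the dissolving. Every unsaturated source arc enters $P$, so $\phi+\vol(P)\ge S$. Thus the drop of $\Phi$ also pays for the calls.
\end{proof}

\subsection{Treating a Bridge}

A search for a fragment must not pay for its largest cell, since that cell may be enlarged many times.

\begin{lemma}\label{lm:bridge}
Let all levels be at least one, and let $v,w$ be distinct cells. If a set of rank one contains both, then the minimal such set $X$ can be found in $\hO(\lv(X))$ time. Otherwise, in $\hO(K)$ time, one can transfer at most two units of excess so that $\ex(v)\ge1$ and $\ex(w)\ge1$.
\end{lemma}

\begin{proof}
In the backward network join a source to $v$ and $w$ by unit arcs. Join each cell to a sink by an arc whose capacity is its excess. The cut with the cells $Y$ on the source side has capacity $\rho(Y)+|\{v,w\}\setminus Y|$. This is $1$ if $Y$ has rank one and contains $v,w$, and it is at least $2$ otherwise.

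For each cell we maintain its active edges in a weight-balanced binary tree, sorted by the original node at the other end, with subtree sums of backward capacities. This adds a factor $O(\log n)$ to the cost of updates. Cut the tree off at its maximal subtrees with at most $d$ edges. The truncated tree of a cell $Z$ has $O(\vol(Z))$ nodes and depth $O(\log n)$.

Route the arcs leaving each cell through its truncated tree, giving each tree arc the total capacity below it. Call the result $N$. Every node of $N$ has $O(d)$ leaving arcs. A cut of $N$ has at least the capacity of the cut that it induces on the cells.

For $S=1,2,4,\dots$, form $N_S$ from $N$ by adding capacity $1/S$ from every cell and every tree node to the sink. After scaling by $S$, Lemma~\ref{lm:local} applies with unit weights and parameter $2S$, and no node is poor. So we get a minimum cut of $N_S$ in $\hO(S)$ time. Let $Y_S$ be its source side. We halt when its capacity is less than $2$.

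Suppose we halt. Then the cells of $Y_S$ form a set of rank one containing $v,w$, so $X$ exists and lies in $Y_S$. Let $X^+$ consist of the cells of $X$ and all their tree nodes. In $N$ this set has cut capacity $1$, which is the minimum. By submodularity, the capacity of $Y_S\cap X^+$ in $N$ is at most that of $Y_S$. In $N_S$ it is then strictly smaller, unless $Y_S\subseteq X^+$. Hence the cells of $Y_S$ are exactly those of $X$.

Suppose conversely that $X$ exists. Take its cells, and the whole trees of all but the largest cell. In the tree of the largest, take only the paths to edges whose other end is in $X$. There are at most $\lv(X)$ such other ends, and the edges to any one of them lie in $O(1)$ leaves. The resulting set has $O(\lv(X)\log n)$ nodes and cut capacity $1$ in $N$. So we halt at some $S=O(\lv(X)\log n)$.

Since $\lv(X)\le K$, we may conclude that $X$ does not exist once $S$ exceeds a suitable multiple of $K\log n$. The network of the first paragraph then has a flow of value $2$. After scaling by $K$, Lemma~\ref{lm:local} finds this flow, with weights $\vol$ and parameter $2K$. No cell is poor, because all levels are at least one.
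\end{proof}

\subsection{The Order of the Search}

Each original node in a cell keeps a list of incident edges, which includes all those open at its cell. The list is filled with all incident edges when the node becomes a cell, and again when it first enters a fragment. Later shrinkings do not change which of these edges are open, since the references agree.

An {\em iteration} at a node of a cell $v$ removes edges from the list of that node one by one. Edges that are hidden or not open at $v$ are dropped. Straight open edges are made active. This continues until the list is empty or one of the following events occurs for an open edge $e$.
\begin{itemize}
\item {\em Growth.} The other end of $e$ is idle. Make it a cell, with the sign for which $e$ is straight, and make $e$ active.
\item {\em Shrinking.} The edge $e$ is a bridge and Lemma~\ref{lm:bridge} returns a set $X$. Shrink $X$.
\item {\em Augmentation.} The edge $e$ is a bridge and Lemma~\ref{lm:bridge} brings a unit of excess to each of its two cells. Move $e$ one unit off its bound. The total excess drops by two.
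\end{itemize}
Next the iteration restores the levels by Lemma~\ref{lm:restore}. Finally it resplits the twins inside each dissolved set and, after an augmentation, $e$ and its twin. The resplit edges are put on the lists of their non-idle ends.

The resplitting is legitimate, because the twins concerned are passive and meet no fragment. This is clear inside a dissolved set. After an augmentation, a fragment at an end of $e$ has rank zero, so it has been dissolved by the time the levels are restored. The twin of $e$ is passive because it is not straight or because one of its ends has been dissolved. Thus (I1)--(I3) and the property of the lists are maintained.

To choose the node for the next iteration, we apply Theorem~\ref{tm:serve} with $S:=n$ to a growing network called the {\em record}. It is built by the following rules.
\begin{itemize}
\item[(R1)] Each time a node becomes a single-node cell, a new {\em copy} of it is added as an inner node. The copy is {\em live} until its cell is dissolved, and {\em dead} afterwards. For a root, the source is joined to the copy by an arc whose capacity is $Q$ times the excess.
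\item[(R2)] When an edge $e$ is made active, an arc of capacity $Qu(e)$ is added between the live copies of its ends. It leaves the end at which $e$ was open.
\item[(R3)] When a set is shrunk, copies in its cells are tied together by opposite arcs of infinite capacity, one pair for each cell merged.
\item[(R4)] Between iterations, every live copy that has a nonempty list and no unserved terminal gets a new terminal of demand one. The copy is joined to it by an arc of infinite capacity.
\end{itemize}
When the terminal of a live copy is served, we perform an iteration at that node. When the terminal of a dead copy is served, we do nothing.

Let $A$ be the number of augmentations so far. As soon as $A\ge k/(300L)$, we dissolve the set of all cells and end the phase, with an integer $x$ of defect $k-2A$. If the serving algorithm stops earlier, we assert that there is no solution.

Let $B$ be the total excess of the roots created by dissolving so far. Contract the tied copies in the record. The changes of $x$ on edges while they were active, multiplied by $Q$, define a preflow on the contracted record that saturates all source arcs. Call it the {\em actual preflow}. Its net inflow at a cell is $Q$ times the sum of two quantities: the excess of the cell (taken at the time of dissolving, for a dead cell), and the excess consumed there by augmentations.

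\begin{lemma}\label{lm:record}
At all times, $QB\le(n+T)/99$ and $\nu\le3QA+7n$.
\end{lemma}

\begin{proof}
There are at most $k+T+B$ copies. By Lemma~\ref{lm:restore}, $B\le H(k+T+B)/K$. Since $K=100HQ$, this gives the first inequality.

A set $P$ is dissolved only when $\cin(P)=0$, and arcs between copies are added only while both are live. So the actual preflow saturates every arc entering the set of dead copies, and is zero on every arc from a dead copy to a live one. Hence the arcs entering the set of dead copies have total capacity at most $Q(2A+B)$.

We now count the terminals, served or not, of live copies. Each one is due to one of the following.
\begin{itemize}
\item The creation of the copy or its first entry into a fragment. This gives at most $2n$ terminals.
\item A shrinking at the copy, or a growth from it whose new copy is still live. This gives at most $2n$.
\item An augmentation. This gives at most $2A$.
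\item A growth from the copy whose new copy is dead. Each such growth leaves an arc of capacity at least $Q$ entering the set of dead copies, so this gives at most $2A+B$.
\end{itemize}
As $2A\le k\le n$, the total is at most $6n+B$. Therefore
$$\nu\le Q(2A+B)+6n+B\le2QA+6n+2(n+T)/99.$$
Substituting $T\le6\nu+n$ from (S1) gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:phase}]
We have $QA\le Qk=\tO(n)$. By Lemma~\ref{lm:record}, (S1) and induction on the number of services, $T=\tO(n)$ throughout. So the record has $\tO(n)$ inner nodes, its source arcs have capacity $\tO(n)$, and it has $\tO(dn)$ arcs and terminals. These are the hypotheses of Theorem~\ref{tm:serve}. The serving algorithm and the handling of the lists take $\hO(n)$ time.

The values $\lv(X)$ over all shrinkings sum to $O(\log n)$ times the number of copies, and $KA=\tO(n)$. So by Lemma~\ref{lm:bridge} the bridges are treated in $\hO(n)$ time.

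Initially $\Phi=0$. A growth raises $\Phi$ by $H^2$. An augmentation lowers excesses by two in total, so it raises $\Phi$ by at most $4HK$. A shrinking does not raise $\Phi$, by convexity. The total increase is $\tO(n)$, so restoring the levels takes $\hO(n)$ time.

Suppose finally that the serving algorithm stops with $A<k/(300L)$. By (S2), some cut separates the source from all unserved terminals and has capacity $QC$, where
$$C\le\frac{24L(3QA+7n)+n}Q\le72LA+\frac k4.$$
No infinite arc crosses this cut. So the cut splits no cell, and all live copies on the source side have empty lists. Let $Y$ be the set of present cells on the source side, and let $Y'$ be the set of the other present cells. Then no edge is open at a cell of $Y$.

The actual preflow sends a net amount of at least $Q\,\ex(Y')$ across the cut. Therefore $\cout(Y)\le C-\ex(Y')$, and
$$\ex(Y)-\cout(Y)\ge k-2A-C\ge\tfrac34k-74LA>0.$$
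By Lemma~\ref{lm:barrier}, there is no solution.
\end{proof}

This completes the proofs of Theorems~\ref{tm:bp} and~\ref{tm:main}.

\section{Applications to Matchings}\label{sec:mat}

The reductions of~\cite[Section~2.1]{GK04} turn maximum $u$-capacitated $b$-matching and maximum bidirected flow into MSFP, changing the numbers of nodes and edges only to $O(n)$ and $O(m+n)$. Theorems~\ref{tm:main} and~\ref{tm:wice} therefore give the following.

\begin{corollary}
For integer data at most $U$, a maximum IS-flow, a maximum bidirected flow and a maximum $u$-capacitated $b$-matching can each be found in expected time $m\log^{O(1)}(nU)+n^{1+o(1)}$.
\end{corollary}

\begin{corollary}
A maximum matching in a general graph with $n$ nodes and $m$ edges can be found in expected time $\tO(m)+n^{1+o(1)}$. For every fixed $\epsilon>0$ this is $\tO(m)$ when $m\ge n^{1+\epsilon}$.
\end{corollary}

\noindent{\bf Remark.}
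The factor $n^{o(1)}$ enters only through the two dynamic structures used to prove Theorem~\ref{tm:serve}. Sections~\ref{sec:local}--\ref{sec:phase} lose only polylogarithmic factors. Hence an $\tO(dS)$-time algorithm for Theorem~\ref{tm:serve}, which is a statement about ordinary flows, would solve MSFP in $M(n,m)+\tO(m)$ expected time at every density. We leave the existence of such an algorithm open.

\end{document}
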